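\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\avP}[1]{\langle #1\rangle_{\Pi}}
\newcommand{\avm}[1]{\langle #1\rangle_{\mm}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\osc}{osc}

\title[Regularity of sub-Riemannian optimal maps]{Discontinuity and partial regularity of sub-Riemannian optimal transport maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C17, 49Q22, 35H20, 35J96}
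\keywords{sub-Riemannian geometry, optimal transport, partial regularity, H-type groups}

\begin{document}

\begin{abstract}
We prove that, on every complete sub-Riemannian manifold of rank smaller than its dimension, there are smooth positive densities which admit no continuous optimal map for the quadratic cost. The obstruction is read off the Jacobian determinant of the exponential map of corank $1$ Carnot groups. In the opposite direction, on ideal manifolds and on all generalized H-type groups, optimal maps between smooth densities are smooth diffeomorphisms outside closed negligible sets. This rests on an $\eps$-regularity theorem at the diagonal, which holds in any step and needs no assumption on abnormal curves.

As a corollary, on any compact sub-Riemannian manifold, the optimal transport between nearby smooth positive densities is unique and is given by a smooth diffeomorphism.
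\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The regularity problem of optimal transport asks whether the cheapest map that moves one smooth density onto another is itself smooth. We consider it on a complete sub-Riemannian manifold $(M,d)$, for the cost $c=d^2/2$.

In Riemannian geometry the problem is well understood. Optimal maps are smooth between convex Euclidean domains, by the work of Caffarelli \cite{Caf}. For general costs, regularity is governed by the condition of Ma, Trudinger and Wang \cite{MTW}. Loeper \cite{Loeper} proved that this condition is necessary for continuity, and that it fails where a sectional curvature is negative. Without it, optimal maps are still smooth outside a closed negligible set, as shown by De Philippis and Figalli \cite{DPF} (see also \cite{FK,GO}). On a compact manifold they are smooth everywhere if the two densities are close \cite{Delanoe}.

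\medskip
In sub-Riemannian geometry, optimal maps were first constructed by Ambrosio and Rigot \cite{AR} on the Heisenberg group, and then by Agrachev and Lee \cite{AL} and by Figalli and Rifford \cite{FR} on larger classes. These include the \emph{ideal} structures, which have no non-constant abnormal minimizers. In the ideal case optimal maps are approximately differentiable almost everywhere \cite{FR}, and their Jacobians satisfy interpolation inequalities \cite{BR-int}. Stability has been studied recently in \cite{HZ}.

To our knowledge, it has remained open whether optimal maps between smooth positive densities are continuous, or at least smooth almost everywhere, even on the Heisenberg group. In this paper we answer both questions. Our starting point is the computation, by Barilari and Rizzi \cite{BR-H}, of the optimal synthesis and of the Jacobian determinant of the exponential map of generalized H-type groups.

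\subsection{Failure of continuity}
The answer to the first question is always negative. Thus no curvature condition can play the role of the Ma--Trudinger--Wang one.

\begin{theorem}\label{t:disc}
Let $M$ be a complete sub-Riemannian manifold of rank $k$ and dimension $n>k$. Let $\mu$ be a probability measure with smooth positive density, and let $U\neq\emptyset$ be open. Then there is a probability measure $\nu$ with smooth positive density, equal to $\mu$ outside a compact subset of $U$, such that no optimal map from $\mu$ to $\nu$ is continuous on $U$.
\end{theorem}

On a corank $1$ group, the Jacobian determinant satisfies $J(tu,0)=t^2J(u,0)$ along straight lines. In \cite{BR-H} this scaling gives the sharpness of the measure contraction property. Here we observe that $1/J(tu,0)$ is the vertical second derivative of the cost. Its strict convexity in $t$ disconnects a contact set of a Kantorovich potential. The obstruction is universal because every non-abelian Carnot group has a corank $1$ quotient. The passage from disconnected contact sets to discontinuous maps follows Loeper \cite{Loeper} and Villani \cite[Chapter 12]{Villani}. The use of quotients is modelled on Kim and McCann \cite{KM}.

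\subsection{Partial regularity}
The answer to the second question is positive.

\begin{theorem}\label{t:partial}
Let $M=\R^m\times\hat M$, where $m\geq0$ and $\hat M$ is ideal. Let $\mu_0,\mu_1$ be probability measures concentrated on bounded open sets $\Omega_0,\Omega_1$, where they have smooth positive densities. Then the optimal plan is unique, and it is induced by a $C^\infty$ diffeomorphism between open subsets of full measure of $\Omega_0$ and $\Omega_1$.
\end{theorem}

This covers the Heisenberg groups and all complete contact manifolds. It also covers all generalized H-type groups, in which a positive amount of mass can travel along abnormal geodesics.

Where the cost is smooth one can apply \cite{DPF}. The difficulty is the set of points that do not move, which can have positive measure. The cost is not $C^2$ at the diagonal, and the linearized equation is only subelliptic there. We treat these points with the following result, in which abnormal minimizers are allowed.

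\begin{theorem}[$\eps$-regularity]\label{t:eps}
Let $M$ be any complete sub-Riemannian manifold. Let $\mu_0,\mu_1$ be compactly supported probability measures with smooth positive densities on a neighborhood $U$ of $x_0$. There is $\eta>0$ with the following property. If $0<r\leq\eta$, and an optimal plan $\pi$ satisfies
\begin{equation}\label{eq:small}
d(x,y)\leq\eta r,\qquad\forall (x,y)\in\supp\pi\ \text{ with } x\in B(x_0,r),
\end{equation}
then on $B(x_0,\eta r)$ the plan $\pi$ is induced by a $C^\infty$ diffeomorphism onto an open subset of $U$. The same $\eta$ works for all densities in a compact set of positive functions of $C^\infty(U)$.
\end{theorem}

As in the variational approach of Goldman and Otto \cite{GO}, we approximate the potential by a solution of the linearized equation. However, we do not iterate this approximation on smaller and smaller scales. We work on a fixed ball and improve a smooth reference transport, by a Nash--Moser scheme \cite{Moser} which tolerates the subelliptic loss of derivatives. The energy identity behind the scheme is a localized form of the uniqueness computation of Lasry and Lions \cite{LL}. We do not know whether Theorem~\ref{t:partial} extends to all non-ideal structures.

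\subsection{Consequences for nearby measures}
Khesin and Lee \cite{KL} proved that two smooth volume forms with the same mass on a compact sub-Riemannian manifold are related by a horizontal flow. For nearby densities, Theorem~\ref{t:eps} shows that the \emph{optimal} transport is smooth as well. No regularity of the distance is required, in contrast with the existence theorems of \cite{AL,FR}.

\begin{cor}\label{c:near}
Let $M$ be a compact sub-Riemannian manifold, and let $\mathcal F$ be a $C^\infty$-compact set of positive probability densities. If $\mu_0,\mu_1\in\mathcal F$ are close enough in the Wasserstein distance, then the optimal plan is unique and is induced by a $C^\infty$ diffeomorphism of $M$.
\end{cor}

\section{Preliminaries}\label{s:prel}

\subsection{Basic definitions}
We refer to \cite{ABB} for background. All structures are smooth, connected, complete, bracket-generating and of constant rank $k$. If $X=(X_1,\dots,X_k)$ is a local orthonormal frame, we set $Xg=(X_1g,\dots,X_kg)$ and $H(\lambda)=\frac12\sum_i\langle\lambda,X_i\rangle^2$. The map $\exp_x:T_x^*M\to M$ is the projection of the time one flow of $H$. Smooth positive measures are locally doubling \cite{NSW}.

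A pair $(x,y)$ is \emph{smooth} if $c$ is smooth near $(x,y)$ and $y'\mapsto-d_xc(\cdot,y')$ is, near $y$, a local inverse of $\exp_x$. In particular, the mixed Hessian of $c$ is invertible there.

\begin{theorem}[\cite{CR,FR,BR-int}]\label{t:ideal}
On an ideal manifold, $c$ is locally semiconcave in charts outside the diagonal. If $x\neq y$, and $c(\cdot,y)$ is touched from below at $x$ by a function with a second order Taylor expansion at $x$, then $(x,y)$ is smooth.
\end{theorem}

\subsection{Nilpotent approximation}\label{s:nil}
We use the following facts from \cite{Bellaiche}. Fix privileged coordinates at $x_0$, with dilations $\delta_r$. As $r\to0$, the fields $X^r_i=r(\delta_{1/r})_*X_i$ converge in $C^\infty_{\mathrm{loc}}$ to a bracket-generating family on $\R^n$. The distances $r^{-1}d(\delta_r\cdot,\delta_r\cdot)$ converge locally uniformly to the distance of this family. The image under $\delta_r$ of a fixed Euclidean ball centered at $0$ lies between $B(x_0,r/C)$ and $B(x_0,Cr)$. For $x_0$ in an open dense set of \emph{regular} points, the limit is a Carnot group of rank $k$ and dimension $n$.

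\subsection{Generalized H-type groups}\label{s:H}
Consider a step $2$ Carnot group with exponential coordinates $(\mathsf x,\mathsf z)\in\R^k\times\R^{n-k}$, and dual coordinates $(u,v)$ for covectors at the identity $e$. Pairing the bracket with $v$ gives a skew-symmetric matrix $L_v$. The group is of \emph{generalized H-type} if $L_v^2=-|v|^2S^2$ for a fixed symmetric matrix $S\geq0$, $S\neq0$. We need three results of \cite{BR-H} (see also \cite{Rizzi} for corank $1$).
\begin{itemize}
\item Each such group is the product of a Euclidean space and an ideal group, and every corank $1$ Carnot group is of generalized H-type.
\item On $\mathcal D=\{(u,v)\mid Su\neq0,\ |v|<2\pi/\|S\|\}$ the map $\exp_e$ is a diffeomorphism onto an open set, and the corresponding geodesics are the unique minimizers.
\item One has $\exp_e(u,0)=(u,0)$, and the Jacobian determinant of $\exp_e$ satisfies
\begin{equation}\label{eq:J}
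J(u,0)=\left(|Su|^2/12\right)^{n-k}.
\end{equation}
\end{itemize}

\subsection{Optimal transport}
See \cite[Chapter 5]{Villani} for duality, cyclical monotonicity and stability. Let $\mu_0,\mu_1$ have compact support. There is a \emph{potential}
\[
\varphi(x)=\max_{y\in\supp\mu_1}\{\bar\varphi(y)-c(x,y)\},
\]
with $\bar\varphi$ continuous, such that all optimal plans are supported in the closed set $\Gamma$ of pairs $(x,y)$ at which the maximum is attained. Thus
\begin{equation}\label{eq:contact}
\varphi(x')\geq\varphi(x)+c(x,y)-c(x',y),\qquad\forall(x,y)\in\Gamma,\ x'\in M.
\end{equation}
Let $D=d(x,y)$. By the triangle inequality,
\begin{equation}\label{eq:slope}
\varphi(x')\geq\varphi(x)-D\,d(x,x')-c(x,x').
\end{equation}
Hence a bound on $D$ in an open set is a Lipschitz bound for $\varphi$ along the curves of that set. Conversely, taking $x'$ on a minimizing geodesic from $x$ to $y$ in \eqref{eq:contact}, we get
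\begin{equation}\label{eq:osc}
D\min\{D,r\}\leq2\osc_{\bar B(x,r)}\varphi,\qquad\forall r>0.
\end{equation}

\begin{theorem}[{\cite[Theorem 1.3]{DPF}}]\label{t:DPF}
Let $O_0,O_1\subset\R^n$ be bounded open sets, carrying smooth probability densities bounded away from $0$ and $\infty$. Let $c$ be a smooth cost on $O_0\times O_1$ with bounded $C^2$ norm. Assume that $y\mapsto D_xc$ and $x\mapsto D_yc$ are injective and that $\det D_{xy}c\neq0$. Then the optimal map is a smooth diffeomorphism between open subsets of full measure of $O_0$ and $O_1$.
\end{theorem}

\section{Jacobian determinant and contact sets}

Given points $x,y_1,y_2$ of a sub-Riemannian manifold and $r>0$, we set
\begin{equation}\label{eq:K}
F_y=c(x,y)-c(\cdot,y),\qquad\Phi=\max\{F_{y_1},F_{y_2},-r^2\},\qquad K=\{y\mid F_y\leq\Phi\}.
\end{equation}
The \emph{contact set} $K=K(x,y_1,y_2,r)$ contains $y_1$ and $y_2$. It is compact, because $F_y(y)\leq\Phi(y)$ implies $d(x,y)\leq\max_id(x,y_i)$.

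\begin{lemma}[Corank $1$ groups]\label{l:corank1}
In a corank $1$ Carnot group, let $|u|=1$, $Su\neq0$, and $y_a=(au,0)$ for $a>0$. Then $y_1$ is an isolated point of $K(e,y_1,y_2,1)$.
\end{lemma}
\begin{proof}
Let $y=\exp_e\lambda$ with $\lambda\in\mathcal D$. Then $F_y$ is smooth near $e$, with $F_y(e)=0$ and $d_eF_y=\lambda$. If $y\in K$, the linear form $\lambda$ is bounded above by the maximum of the forms $(u,0)$ and $(2u,0)$, so it lies on the segment between them. It is therefore enough to prove that $y_a\notin K$ for $1<a<2$.

The differential of $c(e,\cdot)$ at $y$ is the final covector of the geodesic, whose vertical component $v$ is constant in time. Thus $\partial_{\mathsf z}c(e,\cdot)=v$. At $v=0$ we have $\partial\mathsf x/\partial u=\mathrm{Id}$, and Cramer's rule and \eqref{eq:J} give
\[
\partial_{\mathsf z}^2c(e,\cdot)(y_a)=\frac{\partial v}{\partial\mathsf z}=\frac1{J(au,0)}=\frac1{a^2J(u,0)}.
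\]
Since $c((0,s),y_a)=c(e,(au,-s))$, Taylor's formula yields, for $b\in\R$,
\[
F_{y_a}(bs^2u,s)=s^2\left(ab-\frac1{2a^2J(u,0)}\right)+O(s^3).
\]
The bracket is strictly concave in $a$. Given $a\in(1,2)$, choose $b=-1/(a^3J(u,0))$, so that its maximum is attained at $a$. Then $F_{y_a}>\Phi$ at $(bs^2u,s)$ for small $s\neq0$.
\end{proof}

\begin{lemma}[Disconnected contact sets]\label{l:contact}
Let $k<n$, and let $x\in M$ be regular. There is a unit speed minimizing geodesic $\gamma$, defined near $0$ and with $\gamma(0)=x$, such that for small $r$ the points $\gamma(r)$ and $\gamma(2r)$ lie in different components of $K(x,\gamma(r),\gamma(2r),r)$.
\end{lemma}
\begin{proof}
The tangent group $G$ at $x$ is not abelian. Its quotient by a hyperplane of the second layer and by all higher layers is a corank $1$ group $\bar G$, with the same first layer. Choose $u$ as in Lemma~\ref{l:corank1} for $\bar G$. Let $y_1,y_2\in G$ be the points at times $1,2$ of the horizontal line with direction $u$.

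We claim that the projection $y\mapsto\bar y$ maps $K(e,y_1,y_2,1)$ into $K(\bar e,\bar y_1,\bar y_2,1)$. Let $y$ be in the first set, and let $\bar z\in\bar G$. By lifting a geodesic, we find $z$ above $\bar z$ with $d(z,y)=d(\bar z,\bar y)$. The projection is $1$-Lipschitz and $d(e,y_i)=d(\bar e,\bar y_i)$. Hence
\[
F_{\bar y}(\bar z)\leq F_y(z)\leq\max\{F_{y_1}(z),F_{y_2}(z),-1\}\leq\max\{F_{\bar y_1}(\bar z),F_{\bar y_2}(\bar z),-1\},
\]
as claimed. By Lemma~\ref{l:corank1}, no connected subset of $K(e,y_1,y_2,1)$ contains both $y_1$ and $y_2$.

Let $\gamma$ be a short normal geodesic of $M$ through $x$ with $\dot\gamma(0)=u$. Its control is continuous, so $\delta_{1/r}\gamma(ir)\to y_i$. Suppose that the statement fails along a sequence $r\to0$. The images under $\delta_{1/r}$ of the components containing both points are compact and uniformly bounded. A subsequence converges in the Hausdorff sense to a connected set containing $y_1$ and $y_2$. By the convergence of the distances, this set lies in $K(e,y_1,y_2,1)$, a contradiction.
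\end{proof}

\section{Regularity of small solutions}\label{s:small}

In this section we prove a version of Theorem~\ref{t:eps} at unit scale. We work on $\T=\R^n/2\pi\mathbb Z^n$, and $B_r\subset\T$, for $r\leq\pi$, is the Euclidean ball centered at $0$. The norm of $H^s(\T)$ is $\|\cdot\|_s$, and $P_N$ is the projection on the Fourier modes of modulus at most $N$.

Fix a $C^\infty$-compact set $\mathcal K$ of triples $(X,\rho_0,\rho_1)$, where $X$ is a finite bracket-generating family of vector fields on $\T$ and $\rho_0,\rho_1$ are positive functions. All constants below are uniform on $\mathcal K$. There are $\eps\in(0,1]$ and $C$ such that, for continuous $g$ with $Xg\in L^\infty$,
\begin{equation}\label{eq:sub}
\|g\|_\eps\leq C\big(\|Xg\|_0+\|g\|_{L^2(\T\setminus B_3)}\big),\qquad|g(x)-g(y)|\leq C\|Xg\|_{L^\infty}|x-y|^\eps.
\end{equation}
The second inequality is in \cite{NSW}. The first, with $\|g\|_0$ as last term, is H\"ormander's estimate \cite{Hormander,Kohn}. Their constants depend only on finitely many derivatives of $X$ and on a lower bound in the bracket condition. The last term can then be restricted to $\T\setminus B_3$ by Rellich's theorem and the compactness of $\mathcal K$, since solutions of $Xg=0$ are constant.

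\begin{definition}\label{d:small}
An \emph{$\eta$-small solution} consists of a continuous function $\varphi_t(x)$ on $[0,1]\times B_3$, and of a finite measure $\Pi$ on curves $\gamma:[0,1]\to B_3$ with $L^2$ controls, $\dot\gamma=\sum_iu_iX_i(\gamma)$, such that:
\begin{itemize}
\item[(i)] the weak derivatives $\partial_t\varphi$, $X\varphi$ are bounded, $|\varphi|\leq\eta$, $|X\varphi|\leq1$, and $\partial_t\varphi+\frac12|X\varphi|^2\leq0$;
\item[(ii)] for $\Pi$-a.e.\ $\gamma$ and all $t$, one has $\varphi_t(\gamma_t)-\varphi_0(\gamma_0)=\frac12\int_0^t|u|^2$;
\item[(iii)] for $i=0,1$, the law of $\gamma_i$ coincides on $B_2$ with $\rho_i\,dx$.
\end{itemize}
\end{definition}

\begin{prop}\label{p:small}
There is $\eta_0>0$ such that, for every $\eta_0$-small solution, there is a smooth diffeomorphism $T$ of $\T$, with $T(B_1)\subset B_2$, such that $\gamma_1=T(\gamma_0)$ for $\Pi$-a.e.\ $\gamma$ starting in $B_1$.
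\end{prop}

\subsection{Reference flows}
We call $\psi\in C^\infty(\T)$ \emph{admissible} if $\|\psi\|_{C^6}\leq c_0$. Here $c_0$ is so small that the maps $T_t(x)=\exp_x(t\,d_x\psi)$, for $t\in[0,1]$, are diffeomorphisms within $1/10$ of the identity in $C^1$. By the method of characteristics, $\psi_t=(\psi+tH(d\psi))\circ T_t^{-1}$ solves $\partial_t\psi_t+\frac12|X\psi_t|^2=0$, and $T_t$ is the flow of $\sum_i(X_i\psi_t)X_i$.

We describe a small solution in the coordinates given by $T_t$. Set $\mm=\rho_0\,dx$ and
\begin{align*}
Y_i^t&=(T_t^{-1})_*X_i,& w_t&=(\varphi_t-\psi_t)\circ T_t,& 1+f&=\frac{\rho_1\circ T_1}{\rho_0}\det DT_1,\\
\xi_t&=T_t^{-1}(\gamma_t),& \beta&=u-X\psi_t(\gamma_t).
\end{align*}
We usually omit $t$ from $Y^t$. The function $f$ is the error in the Jacobian equation: on $B_{3/2}$, the laws of $\xi_0$ and $\xi_1$ are $\mm$ and $(1+f)\mm$. The chain rule and Definition~\ref{d:small} give
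\begin{equation}\label{eq:moving}
\partial_tw+\tfrac12|Yw|^2\leq0,\qquad\dot\xi=\sum_i\beta_iY_i(\xi),\qquad\frac d{dt}w_t(\xi_t)=\tfrac12|\beta|^2.
\end{equation}
In particular
\begin{equation}\label{eq:mono}
w_1\leq w_t\leq w_0\ \text{ on }B_2,\qquad w_0(\xi_0)\leq w_t(\xi_t)\leq w_1(\xi_1).
\end{equation}
Taking adjoints in $L^2(\mm)$, we define
\[
L_t=\sum_i(Y_i^t)^*Y_i^t,\qquad L=\int_0^1L_t\,dt.
\]

\begin{lemma}[Linearized Jacobian]\label{l:lin}
Let $\psi$ and $\psi'=\psi+g$ be admissible. Denote with a prime the objects associated with $\psi'$, and let $\Theta=T_1^{-1}\circ T_1'$. Then $\|\Theta-\mathrm{id}\|_{C^1}\leq C\|g\|_{C^6}$, $w_0'=w_0-g$ and, uniformly on $B_2$,
\[
w_1'=(w_1-g)\circ\Theta+O(\|g\|_{C^6}^2),\qquad1+f'=(1+f\circ\Theta)\big(1-Lg+O(\|g\|_{C^6}^2)\big).
\]
\end{lemma}
\begin{proof}
Let $z_t=(\psi_t'-\psi_t)\circ T_t$. The formula for $\psi_t$ gives $\|z_t\|_{C^3}\leq C\|g\|_{C^6}$. As in \eqref{eq:moving}, we have $\partial_tz+\frac12|Yz|^2=0$, whence $\|z_t-g\|_{C^2}\leq C\|g\|_{C^6}^2$. Moreover, $\Theta_t=T_t^{-1}\circ T_t'$ is the flow of $\sum_i(Y_iz_t)Y_i$, whose $\mm$-divergence is $-L_tz_t$. The statement now follows from the identities
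\[
w_t'=(w_t-z_t)\circ\Theta_t,\qquad1+f'=(1+f\circ\Theta)\exp\left(-\int_0^1(L_tz_t)\circ\Theta_t\,dt\right).\qedhere
\]
\end{proof}

Assume now that $\psi$ is an admissible trigonometric polynomial of degree at most $N$, with $N\geq1$. Bernstein's inequality gives $\|\psi\|_{C^{6+j}}\leq C_jN^j$. Both $Y^t$ and $f$ are smooth functions of $(t,x,D\psi(x),D^2\psi(x))$, so that
\begin{equation}\label{eq:coeff}
\|Y^t\|_{C^j}+\|f\|_{C^j}\leq C_jN^{\max\{j-4,0\}},\qquad\forall j\geq0.
\end{equation}
Fix a smooth $V\geq0$, equal to $0$ on $B_2$ and to $1$ outside $B_{5/2}$. Applying \eqref{eq:sub} to $g\circ T_t^{-1}$ and integrating in $t$, we get
\begin{equation}\label{eq:coercive}
\|g\|_\eps^2\leq CQ(g),\qquad Q(g):=\int g\,(L+V)g\,d\mm.
\end{equation}
The next lemma follows the method of Kohn and Nirenberg \cite{KN}, keeping track of $N$.

\begin{lemma}[Tame estimate]\label{l:tame}
For $\kappa\geq0$ and $F\in C^\infty(\T)$, the equation $(L+V+\kappa)g=F$ has a smooth solution. For all integers $j\geq0$, with $C_j$ independent of $\kappa,N,\psi$,
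\[
\|g\|_j\leq C_j\big(\|F\|_j+N^j\|F\|_0\big).
\]
\end{lemma}
\begin{proof}
Let $g$ be a smooth solution. By \eqref{eq:coercive}, $\|g\|_0\leq C\|F\|_0$. Let $-\sum a^{pq}\partial_p\partial_q$ be the principal part of $L$, and let $|\alpha|=j\geq1$. By \eqref{eq:coeff}, the terms of order at most $j$ in $[\partial^\alpha,L+V]g$ have $L^2$ norm at most
\[
C\sum_{i\leq j}N^{j-i}\|g\|_i\leq C\big(\|g\|_j+N^j\|g\|_0\big).
\]
The remaining terms are multiples of $\sum_{p,q}(\partial_la^{pq})G_{pq}$, where subscripts denote derivatives, $G$ is a derivative of $g$ of order $j-1$, and $G_l=\partial^\alpha g$. With $s^{pq}=\rho_0\partial_la^{pq}$, integration by parts gives
\[
\sum_{p,q}\int s^{pq}G_{pq}G_l\,dx=\sum_{p,q}\int\left(\tfrac12(\partial_ls^{pq})G_pG_q-(\partial_ps^{pq})G_qG_l\right)dx=O(\|g\|_j^2).
\]
We differentiate the equation, test it with $\partial^\alpha g$ in $L^2(\mm)$, and use \eqref{eq:coercive}. This yields
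\[
\|g\|_{j+\eps}\leq C\big(\|F\|_j+\|g\|_j+N^j\|g\|_0\big),
\]
and $\|g\|_j$ is absorbed by interpolation. The same argument applies to the invertible elliptic operators $L+V+\kappa+\iota\sum_p\partial_p^*\partial_p$, uniformly in $\iota\in(0,1]$. Existence follows as $\iota\to0$.
\end{proof}

\subsection{Improving the reference flow}
We say that $\psi$ is an \emph{$(N,A,r)$-approximation} of a small solution if it is an admissible trigonometric polynomial of degree at most $N$, and
\[
\|w_0\|_{L^2(B_r)}+\|w_1\|_{L^2(B_r)}+\|f\|_{L^2(B_r)}\leq N^{-A}.
\]
Set $\theta=\eps/(n+2\eps)$ and $A_0=(2n+12)/\theta$. Notice that $A_0\geq6n+36$.

\begin{lemma}[Improvement]\label{l:improve}
For each $A\geq A_0$ there is $N_*(A)$ with the following property. Let $N\geq N_*(A)$ and $r\in[5/4,3/2]$. Let $\psi$ be an $(N,A,r)$-approximation of a $1$-small solution, with $\|\psi\|_{C^6}\leq c_0/2$. Then, for some $N'\geq2N$, there is an $(N',A+\eps/32,r-7N^{-\eps/20})$-approximation $\psi'$ with
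\[
\|\psi'-\psi\|_{C^{\lfloor A/2\rfloor}}\leq1/N.
\]
\end{lemma}
\begin{proof}
Set $\sigma=N^{-A}$, $\ell=N^{-\eps/20}$ and $B^i=B_{r-i\ell}$. Choose $\chi_i\in C_c^\infty(B^i)$ with values in $[0,1]$, equal to $1$ on $B^{i+1}$, and with $\|\chi_i\|_{C^j}\leq C_j\ell^{-j}$. From Step 3 on, constants may depend on $A$. We write
\[
\avP{F}=\iint_0^1F(t,\xi_t)\,dt\,d\Pi,\qquad\avm{F}=\iint_0^1F(t,x)\,dt\,d\mm(x),
\]
where the first integrand may also involve $\beta$.

\smallskip
{\bf Step 1.} \emph{The curves $\xi$ are short.} By \eqref{eq:sub}, applied after a fixed cutoff, $w_0$ and $w_1$ are uniformly $\eps$-H\"older on $B_{3/2}$. Interpolation with their $L^2$ bound, and \eqref{eq:mono}, give $|w_t|\leq C\sigma^{2\theta}$ on $B_r$. By \eqref{eq:moving}, $\int|\beta|^2\leq C\sigma^{2\theta}$ on any time interval during which $\xi$ stays in $B_r$. Hence, for large $N$, almost every curve $\xi$ that meets $B^1$ stays in $B_r$, and
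\begin{equation}\label{eq:short}
\operatorname{diam}\xi\leq\tau:=C\sigma^\theta\leq CN^{-2n-12}<\ell.
\end{equation}
This has two consequences. First, for $F$ supported in $[0,1]\times B^1$,
\begin{equation}\label{eq:compare}
|\avP{F}-\avm{F}|\leq C\tau\sup_t\|F(t,\cdot)\|_{C^1}.
\end{equation}
Second, by \eqref{eq:mono} and since $1+f\leq C$, for smooth $h$ and $i\geq0$ we have
\begin{equation}\label{eq:trace}
\avP{\mathbf 1_{B^{i+1}}(w-h)^2}^{1/2}\leq C\big(\|w_0-h\|_{L^2(B^i)}+\|w_1-h\|_{L^2(B^i)}+\tau\|h\|_{C^1}\big).
\end{equation}

\smallskip
{\bf Step 2.} \emph{Energy identity.} Let $\zeta\in C_c^\infty(B^1)$ and $h\in C^\infty(\T)$. Integrating the derivative of $\zeta^2(w_t-h)$ along $\xi$, and using the laws of $\xi_0$ and $\xi_1$, we obtain
\begin{multline}\label{eq:energy}
\avP{\zeta^2(\tfrac12|\beta|^2-\beta\cdot Yh)}+\int\zeta^2(w_0-w_1)\,d\mm\\
=\int\zeta^2(w_1-h)f\,d\mm-2\avP{\zeta(w-h)\,\beta\cdot Y\zeta}.
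\end{multline}
Furthermore, by \eqref{eq:moving},
\begin{equation}\label{eq:HJ}
\tfrac12\avm{\zeta^2|Yw|^2}\leq\int\zeta^2(w_0-w_1)\,d\mm.
\end{equation}
Take $h=0$ and $\zeta=\chi_1$. Then \eqref{eq:trace} and Young's inequality give
\begin{equation}\label{eq:cacc}
\avP{\mathbf 1_{B^2}|\beta|^2}+\int_{B^2}(w_0-w_1)\,d\mm+\avm{\mathbf 1_{B^2}|Yw|^2}\leq C\sigma^2\ell^{-2}.
\end{equation}

\smallskip
{\bf Step 3.} \emph{Smoothing without increasing the energy.} Let $W_t=\chi_2w_t$. By \eqref{eq:mono}, \eqref{eq:cacc} and the bound $|w_t|\leq C\tau^2$,
\begin{equation}\label{eq:W}
\avm{|YW|^2}\leq C\sigma^2\ell^{-2},\qquad\|W_t-W_0\|_0\leq C\tau\sigma\ell^{-1}.
\end{equation}
By \eqref{eq:sub} there is a time $t$ with $\|W_t\|_\eps\leq C\sigma\ell^{-1}$. Therefore
\begin{equation}\label{eq:tail}
\|W_0-P_NW_0\|_0\leq C\sigma\ell^{-1}N^{-\eps}.
\end{equation}
Let $\kappa=N^\eps$, and define $h_1,h_2$ by
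\begin{equation}\label{eq:h}
(L+V+\kappa)h_1=\kappa P_NW_0,\qquad(L+V)h_2=\chi_5(f-Lh_1).
\end{equation}
Lemma~\ref{l:tame} gives $\|h_1\|_j\leq C_j\sigma N^{j+1}$. Interpolating between $\|\chi_5f\|_0\leq\sigma$ and $\|\chi_5f\|_{j'}\leq C_{j'}N^{j'}$, with $j'\geq jA$, we also find $\|\chi_5f\|_j\leq C_j\sigma N^{j+1}$. Using \eqref{eq:coeff} and Lemma~\ref{l:tame} again, we get, for $i=1,2$,
\begin{equation}\label{eq:norms}
\|h_i\|_j\leq C_j\sigma N^{j+3},\qquad\|h_i\|_{C^j}\leq C_j\sigma N^{j+n+3}.
\end{equation}
By \eqref{eq:short} and \eqref{eq:norms}, each error below that contains a factor $\tau$ and is quadratic in $\sigma$ is $O(\sigma^2/N)$.

Let $\zeta=1$ or $\zeta=\chi_4$. We integrate by parts at each time, and then replace $W_t$ with $W_0$ by means of \eqref{eq:W}. This gives
\begin{multline*}
\avm{\zeta^2\,Y(W-h_1)\cdot Yh_1}\\
=\int\zeta^2(W_0-h_1)Lh_1\,d\mm-\avm{(W_0-h_1)Y(\zeta^2)\cdot Yh_1}+O(\sigma^2/N).
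\end{multline*}
The left hand side is at most $\frac12\avm{\zeta^2(|YW|^2-|Yh_1|^2)}$. Since $VW_0=0$, we have pointwise
\[
(W_0-h_1)Lh_1=\kappa(W_0-h_1)(P_NW_0-h_1)+Vh_1^2\geq\tfrac\kappa2(W_0-h_1)^2-\tfrac\kappa2(W_0-P_NW_0)^2.
\]
Together with \eqref{eq:tail}, these facts yield
\begin{multline}\label{eq:resolvent}
\avm{\zeta^2|Yh_1|^2}+\kappa\int\zeta^2(W_0-h_1)^2d\mm\\
\leq\avm{\zeta^2|YW|^2}+2\avm{(W_0-h_1)Y(\zeta^2)\cdot Yh_1}+C\sigma^2\ell^{-2}N^{-\eps}.
\end{multline}
Taking $\zeta=1$ and using \eqref{eq:W}, we obtain, for all $t$,
\begin{equation}\label{eq:close}
\avm{|Yh_1|^2}\leq C\sigma^2\ell^{-2},\qquad\|W_t-h_1\|_0\leq C\sigma\ell^{-1}N^{-\eps/2}.
\end{equation}
Now take $\zeta=\chi_4$ in \eqref{eq:resolvent}. Since $W=w$ on $B^3$, by \eqref{eq:HJ} and \eqref{eq:close},
\begin{equation}\label{eq:noincrease}
\tfrac12\avm{\chi_4^2|Yh_1|^2}\leq\int\chi_4^2(w_0-w_1)\,d\mm+C\sigma^2\ell^{-3}N^{-\eps/2}.
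\end{equation}

\smallskip
{\bf Step 4.} \emph{Approximation by a solution of the linear equation.} Apply \eqref{eq:energy} with $h=h_1$ and $\zeta=\chi_4$. Its right hand side is at most $C\sigma^2\ell^{-3}N^{-\eps/2}$, by \eqref{eq:trace}, \eqref{eq:cacc} and \eqref{eq:close}. We add \eqref{eq:noincrease}, in whose left hand side $\mm$ can be replaced with $\Pi$ by \eqref{eq:compare}. The integrals of $w_0-w_1$ cancel, and we are left with
\begin{equation}\label{eq:excess}
\mathcal E:=\avP{\chi_4^2|\beta-Yh_1|^2}\leq C\sigma^2\ell^{-3}N^{-\eps/2}.
\end{equation}
Let $\omega=\chi_5h_2$, so that $\|\omega\|_{C^2}\leq C\sigma N^{n+5}$. Integrating the derivative of $\omega(\xi_t)$ gives $\int f\omega\,d\mm=\avP{\beta\cdot Y\omega}$. Thus, by \eqref{eq:h} and \eqref{eq:compare},
\[
Q(h_2)=\int(f-Lh_1)\,\omega\,d\mm=\avP{(\beta-Yh_1)\cdot Y\omega}+O(\sigma^2/N).
\]
By \eqref{eq:compare} and \eqref{eq:coercive}, $\avP{|Y\omega|^2}\leq C\ell^{-2}Q(h_2)+C\sigma^2/N$. Since $\chi_4=1$ on $\supp\omega$, Young's inequality gives
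\[
\|h_2\|_0^2\leq CQ(h_2)\leq C\ell^{-2}\mathcal E+C\sigma^2/N\leq C\sigma^2N^{-\eps/4}.
\]
Hence, by \eqref{eq:h} and \eqref{eq:close}, the function $h=h_1+h_2$ satisfies
\begin{equation}\label{eq:harmonic}
Lh=f\ \text{ on }B^6,\qquad\|w_i-h\|_{L^2(B^6)}\leq C\sigma N^{-\eps/8},\quad i=0,1.
\end{equation}

\smallskip
{\bf Step 5.} \emph{The new reference flow.} Let $N'=N^{1+\eps/(32A)}$, $g=P_{N'}h$ and $\psi'=\psi+g$. By \eqref{eq:norms}, $\|g\|_{C^j}\leq C_j\sigma N^{j+n+3}$. For large $N$ this gives the required bound on $\psi'-\psi$, and $\psi'$ is admissible. Choosing $j$ large in terms of $A$, we also have
\[
\|h-g\|_{C^2}\leq C_j\sigma N^{n+5}(N/N')^j\leq C\sigma/N.
\]
We apply Lemma~\ref{l:lin}, and observe that $\Theta(B^7)\subset B^6$, where $f=Lh$. Thus, on $B^7$,
\[
f'=L(h-g)+O(\sigma^2N^{2n+18})=O(\sigma/N).
\]
Similarly, \eqref{eq:harmonic} gives $\|w_i'\|_{L^2(B^7)}\leq C\sigma N^{-\eps/8}$ for $i=0,1$. Since $(N')^{A+\eps/32}\leq N^{A+3\eps/32}$, the lemma follows for large $N$.
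\end{proof}

\subsection{Proof of Proposition~\ref{p:small}}
Choose $N_0\geq N_*(A_0)$ so large that $2/N_0\leq c_0/2$ and $7\sum_{j\geq0}(2^jN_0)^{-\eps/20}\leq1/4$. Almost every curve of an $\eta_0$-small solution has diameter at most $C\sqrt{\eta_0}$. Hence
\[
\left|\int g\,(\rho_1-\rho_0)\,dx\right|\leq C\sqrt{\eta_0}\,\|g\|_{C^1},\qquad\forall g\in C_c^1(B_2).
\]
Taking for $g$ the product of $\rho_1-\rho_0$ with a cutoff, we see that $\psi^0=0$ is an $(N_0,A_0,3/2)$-approximation if $\eta_0$ is small.

We construct $(N_j,A_j,r_j)$-approximations $\psi^j$, with $N_j\geq N_*(A_j)$, by applying Lemma~\ref{l:improve} repeatedly. We set $A_{j+1}=A_j+\eps/32$ if $N_{j+1}\geq N_*(A_j+\eps/32)$, and $A_{j+1}=A_j$ otherwise. The choice of $N_0$ ensures that $r_j\geq5/4$ and $\|\psi^j\|_{C^6}\leq c_0/2$ for all $j$. Since $N_j\geq2^jN_0$, we have $A_j\to\infty$, and $\psi^j$ converges in every $C^l$ norm to an admissible $\psi$.

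Let $T=\exp(d\psi)$. The constant in \eqref{eq:short} does not depend on $A$. Passing to the limit there, we obtain $T^{-1}(\gamma_1)=\gamma_0$ for $\Pi$-a.e.\ $\gamma$ starting in $B_1$. \qed

\section{Proof of the main results}

\subsection{Proof of Theorem~\ref{t:disc}}
We can assume that $U$ is bounded. Take a regular $x\in U$, and $\gamma,r$ as in Lemma~\ref{l:contact}, with $\bar B(x,5r)\subset U$. We use the notation \eqref{eq:K}, with $y_i=\gamma(ir)$.

\smallskip
{\bf Step 1.} We define a singular target. Let $T_\infty(z)=y_i$, where $i$ is the first index such that $\Phi(z)=F_{y_i}(z)$, and $T_\infty(z)=z$ if there is none. Then $\nu_\infty=(T_\infty)_\sharp\mu$ coincides with $\mu$ outside $B(x,5r)$.

The function $\Phi+c(\cdot,y_i)$ attains its minimum exactly on $\{\Phi=F_{y_i}\}$. If $\Phi(y)=-r^2$, then $\Phi+c(\cdot,y)$ attains its minimum only at $y$. By duality, $T_\infty$ is optimal. Moreover, each pair $(z,y)$ in the support of an optimal plan $\pi_\infty$ from $\mu$ to $\nu_\infty$ satisfies
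\begin{equation}\label{eq:cases}
y=y_i\ \text{ and }\ \Phi(z)=F_{y_i}(z),\qquad\text{or}\qquad y=z\ \text{ and }\ \Phi(z)=-r^2.
\end{equation}
Since $\mu$ has full support, every $z\in M$ occurs in such a pair. Let $E_i$ be the closed set of points $z$ with $(z,y_i)\in\supp\pi_\infty$. As $F_{y_i}(\gamma(t))=irt-t^2/2$, for small $t>0$ we have $\gamma(-t)\in E_1$ and $\gamma(t)\in E_2$. Thus $x\in E_1\cap E_2$.

\smallskip
{\bf Step 2.} We claim that, if $\Gamma'=\supp\pi_\infty\cup\{(x,y)\}$ is $c$-cyclically monotone, then $y\in K$. Rockafellar's construction \cite[proof of Theorem 5.10]{Villani} gives a real function $\varphi$ on $M$ which satisfies \eqref{eq:contact} for the pairs of $\Gamma'$. By \eqref{eq:slope} and \eqref{eq:cases}, it is continuous. The difference $\varphi-\Phi$ is constant on each $E_i$. It is locally constant outside $E_1\cup E_2$, where $\Phi=-r^2$ and $|\varphi(z)-\varphi(z')|\leq c(z,z')$. Hence it has countable range, and it is constant. Then \eqref{eq:contact} for the pair $(x,y)$ reads $\Phi\geq F_y$.

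\smallskip
{\bf Step 3.} Let $\nu_j\to\nu_\infty$ weakly, where each $\nu_j$ has a smooth positive density and equals $\mu$ outside a compact subset of $U$. Suppose that, for every $j$, there is an optimal map $T_j$ from $\mu$ to $\nu_j$ which is continuous on $U$. Over $U$, the support of the associated plan $\pi_j$ is the graph of $T_j$. The costs are bounded so, along a subsequence, $\pi_j$ converges to an optimal plan $\pi_\infty$ \cite[Theorem 5.20]{Villani}. By Step 1, there are $x_j^i\to x$ with $T_j(x_j^i)\to y_i$, for $i=1,2$.

By Lemma~\ref{l:contact}, there is a bounded open set $O$ with $y_1\in O$, $y_2\notin\bar O$ and $\partial O\cap K=\emptyset$. For large $j$, a minimizing geodesic from $x_j^1$ to $x_j^2$ lies in $U$, and contains a point $z_j$ with $T_j(z_j)\in\partial O$. Along a subsequence, $(z_j,T_j(z_j))\to(x,y)$ with $y\in\partial O$. Cyclical monotonicity passes to the limit, so $y\in K$ by Step 2. This is a contradiction. \qed

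\subsection{Proof of Theorem~\ref{t:eps}}
Let $\eta\leq1/4$ be such that $B(x_0,\eta)\subset U$. Normalize the potential by $\varphi(x_0)=0$, and set
\[
\varphi_0=\varphi,\qquad\varphi_t(z)=\inf_{x\in M}\left\{\varphi(x)+\frac{d(x,z)^2}{2t}\right\},\quad0<t\leq1.
\]

{\bf Step 1.} Each point of $B(x_0,r)$ is the first entry of a pair of $\supp\pi$. By \eqref{eq:small} and \eqref{eq:slope}, $\varphi$ is $\eta r$-Lipschitz along the curves of this ball. Let $z\in B(x_0,r/2)$, $x\in M$ and $D=d(x,z)$. We use the Lipschitz bound on a minimizing geodesic from $z$ to $x$, up to distance $r/2$ from $z$, and then \eqref{eq:slope}. We obtain
\[
\varphi(x)\geq\varphi(z)-\eta rD-\tfrac12\max\{D-r/2,0\}^2.
\]
It follows that $\varphi(x)+D^2/(2t)>\varphi(z)$ whenever $D>2t\eta r$. Thus the infimum defining $\varphi_t(z)$ is attained, and only at points within $2t\eta r$ of $z$. Consequently, on $[0,1]\times B(x_0,r/2)$ we have $|\varphi_t|\leq\eta r^2$, and $\varphi_t$ is locally Lipschitz, with slope at most $2\eta r$ in space and $2\eta^2r^2$ in time.

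The triangle inequality gives $\varphi_{t+s}(z')\leq\varphi_t(z)+d(z,z')^2/(2s)$. Applied along the flow of $\sum_ia_iX_i$, for $a\in\mathbb Q^k$, this yields $\partial_t\varphi+a\cdot X\varphi\leq|a|^2/2$ almost everywhere. Hence $\partial_t\varphi+\frac12|X\varphi|^2\leq0$.

By measurable selection, we lift $\pi$ to a measure on constant speed minimizing geodesics. For these, \eqref{eq:contact} and the previous inequalities give $\varphi_t(\gamma_t)=\varphi(\gamma_0)+t\,c(\gamma_0,\gamma_1)$. Those which start or end in $B(x_0,r/2)$ have length at most $2\eta r$.

\smallskip
{\bf Step 2.} Fix privileged coordinates at $x_0$. Let $s=r/C$, with $C$ independent of $r$ and such that $\delta_s(B_\pi)\subset B(x_0,r/2)$. We extend the fields $X_i^s$ from $\bar B_3$ to $\T$ with a cutoff equal to $1$ near $\bar B_3$. We add the fields $\chi\partial_1,\dots,\chi\partial_n$, where the smooth function $\chi$ vanishes exactly on $\bar B_3$. With the same cutoff, we interpolate between the densities composed with $\delta_s$ and the constant $1$. By Section~\ref{s:nil}, for small $s$ these data lie in a single compact set $\mathcal K$ as in Section~\ref{s:small}. This remains true when the densities range in a compact set.

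Keep only the geodesics which start or end in $\delta_s(B_2)$, transform them by $\delta_{1/s}$, and divide their measure by $\det\delta_s$. If $\eta$ is small, by Step 1 they stay in $B_3$ and, together with $s^{-2}\varphi_t\circ\delta_s$, they form an $\eta_0$-small solution. Proposition~\ref{p:small} gives the conclusion on $\delta_s(B_1)$, which contains $B(x_0,\eta r)$ for small $\eta$. \qed

\subsection{Proof of Theorem~\ref{t:partial}}
Write $x=(a,p)$ and $y=(b,q)$ for points of $\R^m\times\hat M$, and fix an optimal plan $\pi$. Let $\Sigma$ be the closed set of points $x$ such that $(x,y)\in\Gamma$ for some $y$ with $q=p$.

\smallskip
{\bf Step 1.} Near a point outside $\Sigma$, the potential is a maximum of uniformly semiconvex functions, by Theorem~\ref{t:ideal}. By Alexandrov's theorem, it has a second order expansion at almost every $x\notin\Sigma$. For such $x$, if $(x,y)\in\Gamma$, then $(x,y)$ is smooth by \eqref{eq:contact} and Theorem~\ref{t:ideal}. In particular $y=\exp_x(d_x\varphi)$ is unique.

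\smallskip
{\bf Step 2.} The function $\varphi(a,p)+|a|^2/2$ is convex in $a$. Hence almost every $x_0=(a_0,p_0)\in\Sigma$ is a density point of $\Sigma$, with respect to metric balls, at which $\varphi(\cdot,p_0)$ has a second order expansion. Let $(x_0,(b_0,p_0))\in\Gamma$. Translating $\mu_0$ and $\mu_1$ separately along $\R^m$ preserves optimality and, up to the change of variable, adds to $\varphi$ an affine function of $a$. So we can assume that $a_0=b_0=0$ and $\varphi(x_0)=0$. Then, for a symmetric matrix $R\geq0$,
\[
\varphi(a,p_0)=\tfrac12(Ra-a)\cdot a+o(|a|^2).
\]

Let $\omega(r)=\max_{\bar B(x_0,r)}|\varphi|$ and $\Lambda=r+4\omega(3r)/r$. By \eqref{eq:osc}, $d(x,y)\leq\Lambda$ for $(x,y)\in\Gamma$ with $x\in B(x_0,2r)$. Hence $\varphi$ is $\Lambda$-Lipschitz along the curves of this ball. For two points $x=(a,p)$ and $x'=(a',p')$ of $\Sigma\cap B(x_0,2r)$, inequality \eqref{eq:contact} gives the better bound
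\[
|\varphi(x)-\varphi(x')|\leq\Lambda|a-a'|+c(x,x').
\]
Given $(a,p)\in B(x_0,r)$, divide a minimizing geodesic from $(a,p_0)$ to $(a,p)$ into $j$ equal parts. By the doubling property, each division point is within $o(r)$ of $\Sigma$. Therefore
\[
|\varphi(a,p)-\varphi(a,p_0)|\leq j\Lambda\,o(r)+j\big(r/j+o(r)\big)^2.
\]
Letting $j\to\infty$ slowly as $r\to0$, we see that the left hand side is $o(r^2+\omega(3r))$. In particular $\omega(r)\leq Cr^2+\omega(3r)/18$ for small $r$, and iteration gives $\omega(r)=O(r^2)$. We conclude that
\begin{equation}\label{eq:expansion}
\varphi(a,p)=\tfrac12(Ra-a)\cdot a+o(r^2)\qquad\text{on }B(x_0,r).
\end{equation}
By \eqref{eq:osc}, $(b_0,p_0)$ is the only $y$ with $(x_0,y)\in\Gamma$. Together with Step 1, this shows that $\pi$ is unique and is induced by a map $T$. By symmetry, for almost every $y\in\Omega_1$ there is only one $x$ with $(x,y)\in\supp\pi$.

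\smallskip
{\bf Step 3.} Almost everywhere on $\Sigma$ we have $T(a,p)=(a+\nabla_a\varphi,p)$. By the area formula on each slice $\R^m\times\{p\}$, the points of Step 2 with $\det R=0$ are mapped into a null set. Hence, for almost every $x_0\in\Sigma\cap\Omega_0$, we have $R>0$ and $T(x_0)\in\Omega_1$.

After the translations of Step 2, apply $a\mapsto R^{1/2}a$ to $\mu_0$ and $b\mapsto R^{-1/2}b$ to $\mu_1$. This preserves $a\cdot b$, and thus optimality. By \eqref{eq:expansion}, the new potential is $o(r^2)$ on $B(x_0,r)$. Then \eqref{eq:osc} gives \eqref{eq:small} for small $r$. By Theorem~\ref{t:eps}, near $x_0$ the map $T$ agrees almost everywhere with a smooth local diffeomorphism into $\Omega_1$.

\smallskip
{\bf Step 4.} Cover the smooth pairs of $\Omega_0\times\Omega_1$ by countably many products $U_0\times U_1$ of coordinate balls, so small that the cost and the densities satisfy the assumptions of Theorem~\ref{t:DPF}. Let $O_0$ be the set of $x\in U_0$ such that all pairs $(x,y)\in\supp\pi$ have $y\in U_1$, and define $O_1$ symmetrically. These sets are open, since $\supp\pi$ is compact. By Step 2, the restriction of $\pi$ to $U_0\times U_1$ has marginals $\mu_0|_{O_0}$ and $\mu_1|_{O_1}$. It is optimal for them, so Theorem~\ref{t:DPF} applies to it after normalization.

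Combining this with Steps 1 and 3, we find an open set of full measure in $\Omega_0$ on which $T$ agrees almost everywhere with a smooth local diffeomorphism into $\Omega_1$. The latter is injective, for otherwise an open subset of $\Omega_1$ would be covered twice, against Step 2. Its image is open and has full measure. \qed

\subsection{Proof of Corollary~\ref{c:near}}
Consider a sequence of optimal plans between measures of $\mathcal F$, with costs tending to $0$. Along a subsequence, they converge to a plan whose support is the whole diagonal, and their normalized potentials converge uniformly to some $\varphi$. In the limit, \eqref{eq:contact} gives $\varphi(x')\geq\varphi(x)-c(x,x')$ for all $x,x'$. Hence $\varphi$ is constant and, by \eqref{eq:osc}, the maximum of $d$ on the supports tends to $0$.

Cover $M$ by finitely many of the balls $B(x_0,\eta^2)$, with $\eta=\eta(x_0)$ as in Theorem~\ref{t:eps}. If $\mu_0,\mu_1\in\mathcal F$ are close enough, every optimal plan satisfies \eqref{eq:small} with $r=\eta$ at each center, and so it is induced by a smooth map. This applies also to the mean of two optimal plans, which gives uniqueness. Exchanging $\mu_0$ and $\mu_1$ provides a smooth inverse. \qed

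\end{document}
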